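\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tw}{\widetilde\omega}
\title{A Lower Bound on the Top Lyapunov Exponent for Navier--Stokes Flows with Finitely Many Forced Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the linearized two-dimensional stochastic Navier--Stokes equation has a finite top Lyapunov exponent when only finitely many Fourier modes are forced. The same holds for a passive scalar carried by the flow, at every diffusivity $\kappa>0$, and the exponent is at least $-C_\varepsilon\kappa^{-3-\varepsilon}$ for small $\kappa$. This settles the case left open by Hairer, Punshon-Smith, Rosati and Yi, whose theorem requires noise on every mode. Two nonparallel wave vectors, driven by four Brownian motions, suffice at any viscosity. The proof pairs the solution with adjoint states whose terminal data depend holomorphically on Brownian increments, along a partition chosen so that diffusion pays for the smallness of the pairing. As a consequence, two distinct Navier--Stokes solutions driven by the same noise almost surely do not approach each other faster than exponentially.
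\end{abstract}

\section{Introduction}

A nonzero solution of the heat equation on a torus decays at most exponentially. A time-dependent incompressible drift can destroy this property \cite{Rowan}. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} ruled out superexponential decay when the drift solves the two-dimensional Navier--Stokes equations with noise on every Fourier mode. Their method does not reach finitely many forced modes or Galerkin truncations, and they left these cases open \cite[\S1.5]{HPRY}. We prove that their bound holds in both.

Let $H$ be the space of real mean-zero functions in $L^2(\T^2)$, where $\T^2=(\R/2\pi\Z)^2$ carries normalized Lebesgue measure, and write $\norm\cdot$ for its norm. Put $k^\perp=(-k_2,k_1)$ and $B(f,g)=(\nabla^\perp\Delta^{-1}f)\cdot\nabla g$. The vorticity solves
\begin{equation}
\begin{gathered}
 \mathrm d\omega+B(\omega,\omega)\dd t=\nu\Delta\omega\dd t+\mathrm d\zeta,\\
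 \zeta_t=\sum_{m\in\mathcal Z}\big(q_m\cos(m\cdot x)W^m_t+q'_m\sin(m\cdot x)\widetilde W^m_t\big).
\end{gathered}
\label{ns}
\end{equation}
Here $\nu>0$, the set $\mathcal Z\subset\Z^2\setminus\{0\}$ is finite and contains no two opposite vectors, and $q_m,q'_m$ are real. The $W^m,\widetilde W^m$ are independent Brownian motions with filtration $(\F_t)$. For $\omega_0\in H$ the equation has a pathwise unique global solution, which is a Markov process \cite[Chapter~2]{KS}. The linear equations of \cite{HPRY} are
\begin{equation}
 \partial_t\rho+L[\omega]\rho=\kappa\Delta\rho,\qquad
 L[\omega]\rho=B(\omega,\rho)+\iota B(\rho,\omega),\qquad \iota\in\{0,1\}.
\label{linear}
\end{equation}
For $\iota=0$ this is the advection--diffusion equation. For $\iota=1$ and $\kappa=\nu$ it is the linearization of \eqref{ns}. Its top Lyapunov exponent is the exponential growth rate of the norm of the solution operator on $H$.

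For noise with covariance $|k|^{-a}$ on every mode, $a>10$, the bound of \cite{HPRY} on this exponent is $-C_\varepsilon\kappa^{-3-\varepsilon}$. The proof shows that high frequencies are unstable, an idea going back to Hairer and Rosati \cite{HR}. It relies on the high modes of the noise to send mass directly to low modes of $\rho$. Punshon-Smith and Rosati \cite{PR} then studied unique ergodicity of the projective process. Velocities that are white in time are treated in \cite{CC,Stacy}; in particular, R.~and D.~Chemnitz \cite{CC} obtained a bound independent of $\kappa$ for a model with four shear modes. In the opposite direction, exponential decay of scalars uniformly in $\kappa$ is proved in \cite{BBPS} for nondegenerate noise. For finitely many forced modes, unique ergodicity of \eqref{ns} is due to Hairer and Mattingly \cite{HM}, and exponential mixing of scalars to Cooperman and Rowan \cite{CR}. We know of no earlier finite lower bound in that setting.

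Our starting point is the counterexample of Huang and Liu \cite{HL} in stochastic control. They test a stochastic heat equation against adjoint states whose terminal data are products of Brownian increments. Each increment costs a power of its step length, and a recursion selects the steps so that the Gaussian decay of the heat kernel pays this cost. We move the scheme from position to frequency. To lower the frequency from $N$, we use a terminal datum that is holomorphic in a combination of Brownian increments. The resulting pairing behaves like a polynomial of degree $O(N)$ in these increments and is at least $e^{-CN\log N}$. The Gaussian factor $e^{-\kappa t|k|^2}$ pays this cost on each step of a recursively chosen partition. The estimates of \cite{HL} are in mean square; we obtain almost sure ones from Cartan's lemma. The other tools are classical: fast large controls \cite{AS}, shears with random phases \cite{Pie}, analytic norms \cite{FT,Chemin}, and convex weights in time \cite{AN}.

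\section{The lower bound}

Assume that the noise satisfies
\begin{equation}
 q_{m_i}q'_{m_i}\ne0\quad(i=1,2)\qquad\text{for two nonparallel vectors }m_1,m_2\in\mathcal Z .
\label{hyp}
\end{equation}
This covers the hypoelliptic forcings of \cite{HM}, for example $\mathcal Z=\{(1,0),(1,1)\}$. Define the frequency of the solution by $Q_t=\norm{\nabla\rho_t}/\norm{\rho_t}$.

\begin{theorem}\label{thm:main}
Assume \eqref{hyp}, and let $\varepsilon>0$ and $p\ge1$. There are constants $C,r$, depending only on $\nu$, the noise, $\varepsilon$ and $p$, with the following property. For $\iota\in\{0,1\}$, $0<\kappa\le1+\nu$, and deterministic $\omega_0,\rho_0\in H$ with $\rho_0\ne0$, the solution $\rho_t$ never vanishes,
\begin{equation}
 \sup_{t\ge1}\E Q_t^p\le C\big(\kappa^{-(2+\varepsilon)p}+\norm{\omega_0}^r\big),
\label{moments}
\end{equation}
and almost surely
\begin{equation}
 \liminf_{t\to\infty}\frac1t\log\norm{\rho_t}\ge-C\kappa^{-3-\varepsilon}.
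\label{rate}
\end{equation}
In particular, the top Lyapunov exponent is at least $-C\kappa^{-3-\varepsilon}$.
\end{theorem}

The restriction $\kappa\le1+\nu$ only fixes the constants; any other upper bound would do. The theorem also holds if the nonlinearity in \eqref{ns} is removed or replaced by a Galerkin truncation. Indeed, the proof uses only its Fourier bound \eqref{fourier}, conservation of enstrophy, and its vanishing on shear flows.

Two directions are necessary. If all vectors in $\mathcal Z$ are parallel to $m$, take $\omega_0=0$ and $\rho_0=\cos(nm\cdot x)$. Then $L[\omega]\rho=0$, and the decay rate $\kappa n^2|m|^2$ is unbounded in $n$. The Batchelor scale conjecture \cite{MD} predicts a bound in \eqref{rate} independent of $\kappa$, which we do not prove.

\section{Proof of Theorem \ref{thm:main}}

The constants $C,c>0$ do not depend on $\kappa$ or on the data. Fourier indices range over $\Z^2\setminus\{0\}$, and $\ip fg=\int fg$ is bilinear also for complex functions. For a number $\gamma\ge0$ put
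\[
 |f|_\gamma=\sum_k|k|^2e^{\gamma|k|}|\hat f_k|.
\]
If $w$ and $\gamma$ depend on a time $s$ in a given interval, put $[w]^\gamma_k=\sup_se^{\gamma(s)|k|}|\hat w_k(s)|$.

\paragraph{Basic estimates.}
In Fourier variables,
\begin{equation}
 \widehat{B(f,g)}_k=\sum_{j+l=k}\frac{j^\perp\cdot l}{|j|^2}\hat f_j\hat g_l,
 \qquad \frac{|j^\perp\cdot l|}{|j|^2}\le\frac{\min(|k|,|l|)}{|j|}.
\label{fourier}
\end{equation}
Since $|k|\le2|j||l|$, this gives $\norm{\nabla B(\rho,\omega)}\le2|\omega|_0\norm\rho$. The transpose of $L[\omega]$ is $L^\top[\omega]v=-B(\omega,v)+\iota T[\omega]v$, where $T[\omega]$ is the transpose of $B(\cdot,\omega)$. Hence
\begin{equation}
\begin{gathered}
 \norm{T[\omega]v}\le2|\omega|_0\norm v_{H^{-1}},\\
 \big|\widehat{(L^\top[\omega]v)}_k\big|\le2\sum_{j+l=k}|j|\min(|k|,|l|)\,|\hat\omega_j||\hat v_l| .
\end{gathered}
\label{transpose}
\end{equation}

It\^o's formula and $\ip{B(\omega,\omega)}\omega=0$ give
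\begin{equation}
 \E\norm{\omega_t}^r\le e^{-\nu t}\norm{\omega_0}^r+C_r,\qquad r\ge2 .
\label{enstrophy}
\end{equation}
We deduce that, for each $n\ge1$,
\begin{equation}
 \Prob\big(|\omega_t|_{1/R}>R^4\big)\le C_nR^{-n}\big(1+\norm{\omega_0}^{2n}\big),\qquad t\ge\tfrac12,\quad R\ge1 .
\label{analytic}
\end{equation}
We may take $R$ large. Restart \eqref{ns} at time $t-\sigma$, where $\sigma=4/(\nu R^2)$. Solve its mild form on $[0,\sigma]$ in the norm $\norm{[\omega]^\gamma}_{\ell^2}$ with $\gamma(s)=\sqrt{\nu s}$. Outside an event of probability $Ce^{-cR^2}$, the noise moves by at most one in $H$ during this time. The linear terms then have norm at most $C(1+\norm{\omega_{t-\sigma}})$. For $s'\le s$,
\[
 (\gamma(s)-\gamma(s'))|k|-\nu|k|^2(s-s')\le\tfrac12-\tfrac\nu2|k|^2(s-s').
\]
So the Duhamel integral of $B(f,g)$ has $k$th component at most
\[
 C\sigma^{1/4}|k|^{-1/2}\sum_{j+l=k}|j|^{-1}[f]^\gamma_j[g]^\gamma_l .
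\]
As $|k|^{-1/2}\in\ell^6$ and $|j|^{-1}\in\ell^3$, the inequalities of H\"older and Young bound this bilinear map by $C\sigma^{1/4}$. If $\norm{\omega_{t-\sigma}}\le cR^{1/2}$, contraction gives a solution of norm at most $CR^{1/2}$. Since $\gamma(\sigma)=2/R$, the Cauchy--Schwarz inequality gives $|\omega_t|_{1/R}\le CR^{7/2}\le R^4$. Now \eqref{analytic} follows from \eqref{enstrophy}. The same argument, with $R$ depending on the path, shows that $\omega$ is spatially analytic, locally uniformly in $t>0$.

Thus $\rho$ is spatially smooth for $t>0$. As long as $\rho\ne0$, the function $\pi=\rho/\norm\rho$ satisfies
\[
 \tfrac12\tfrac{\mathrm d}{\mathrm dt}Q^2=-\kappa\norm{(\Delta+Q^2)\pi}^2+\ip{L[\omega]\pi}{(\Delta+Q^2)\pi}.
\]
Integrating by parts and using $Q\ge1$, we obtain
\begin{equation}
 \frac{\mathrm d}{\mathrm dt}\log Q\le5|\omega|_0,\qquad
 \Big|\frac{\mathrm d}{\mathrm dt}\log\norm\rho+\kappa Q^2\Big|\le2|\omega|_0 .
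\label{quotient}
\end{equation}
Consequently $\rho$ never vanishes, and $Q$ is locally bounded on $(0,\infty)$.

\paragraph{One step of the descent.}
Fix $0<\delta\le1/100$ with $2/(1-50\delta)\le2+\varepsilon$. For $N>1$ define
\[
 R=N^\delta,\qquad \eta=R^{-2},\qquad \theta=\eta^6=R^{-12},\qquad h=N^{-3},\qquad \tau=\frac{R^{13}}{\kappa N}.
\]
Let $N\ge N_*=C_*\kappa^{-2-\varepsilon}$, with $C_*$ sufficiently large. Then $N$ is large and $\kappa^2N\ge R^{50}$, so
\begin{equation}
 4h\le\tau\le R^{-12}N^{-1/2},\qquad R^4\tau\le R^{-58},\qquad
 \frac{\tau}{\kappa\theta}\le R^{-25},\qquad \kappa\theta N^2\tau=RN .
\label{parameters}
\end{equation}
The main estimate is that, for deterministic data,
\begin{equation}
 Q_0\le N\ \text{ and }\ |\omega_0|_{1/R}\le R^4
 \quad\Longrightarrow\quad
 \Prob\big(Q_\tau>(1-\theta)N\big)\le N^{-p-1}.
\label{descent}
\end{equation}
We prove it in the next five paragraphs, with $\norm{\rho_0}=1$.

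\paragraph{Shears that lower the frequency.}
For $m\in\{m_1,m_2\}$, $a>0$ and $\alpha\in\R$, consider the shear
\[
 x\mapsto x+am^\perp\sin(m\cdot x+\alpha).
\]
It is the time-one flow of the velocity with vorticity $a|m|^2\cos(m\cdot x+\alpha)$. Transport a function by this shear, expand $e^{iy\sin\vartheta}=\sum_nJ_n(y)e^{in\vartheta}$, and average over $\alpha$. The squared moduli of the Fourier coefficients are then transformed by the Markov kernel
\[
 k\mapsto k+nm\quad\text{with probability }J_n(y)^2,\qquad y=a|k\cdot m^\perp| .
\]
The law of $n$ is symmetric. By Parseval's identity its second moment is $y^2/2$ and its fourth moment is $3y^4/8+y^2/2$. For $y\ge1$, the inequalities of Paley--Zygmund and Markov show that $y/2\le|n|\le3y$ with probability at least $1/16-1/81>1/20$. Choosing the sign of $n$ opposite to that of $k\cdot m$, we have, with probability at least $1/40$,
\begin{equation}
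 y/2\le|n|\le3y,\qquad |k+nm|^2\le|k|^2-y|k\cdot m|+9y^2|m|^2 .
\label{jump}
\end{equation}

Let $|k|>N/2$. Suppose first that $|k\cdot m||k\cdot m^\perp|\ge\eta^{5/2}|k|^2$ for $m=m_1$ or $m=m_2$. Use this $m$ with $a=\eta^3$. Then $y\ge1$, and \eqref{jump} multiplies $|k|^2$ by at most $1-\eta^{11/2}+C\eta^6$.

Otherwise $k$ is nearly parallel or nearly orthogonal to each $m_i$. Since $m_1,m_2$ are not parallel, after relabeling we have $|k\cdot m_1|+|k\cdot m_2^\perp|\le C\eta^{5/2}|k|$. Apply the shear with $(m,a)=(m_1,\eta^2)$. On the event \eqref{jump}, the new wave vector $k'$ satisfies
\[
 |k'|^2\le(1+C\eta^4)|k|^2,\qquad |k'\cdot m_2^\perp|\asymp\eta^2|k|,\qquad |k'\cdot m_2|\asymp|k|,
\]
because $m_1\cdot m_2^\perp\ne0$. Next apply the shear with $(m,a)=(m_2,\eta)$ and an independent phase. Here $y\asymp\eta^3|k|$, which exceeds one, and \eqref{jump} leaves a squared length at most $(1-c\eta^3+C\eta^4)|k|^2$.

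In both cases, with probability at least $1/1600$, the final wave vector has length at least $N/3$ and squared length at most $(1-5\theta)|k|^2$. Since $Q_0\le N$, the modes with $|k|^2\le(1+\theta)N^2$ carry at least $\theta/2$ of the mass $\sum|\hat\rho_{0,k}|^2$. They fall into five classes: the four just described, and the class $|k|\le N/2$, for which we use no shear. One class carries mass at least $\theta/10$. Fix phases that do at least as well as the average. We obtain a composition $\Phi$ of at most two shears and a function $f\in H$ with
\begin{equation}
 \norm f=1,\qquad \hat f_k=0\ \text{ for }|k|^2>(1-4\theta)N^2,\qquad
 \ip{f\circ\Phi}{\rho_0}\ge cR^{-6}.
\label{signal}
\end{equation}
Here $f$ is a normalized Fourier projection of $\rho_0\circ\Phi^{-1}$. If a shear is used, we also have $\hat f_k=0$ for $|k|<N/3$.

\paragraph{The Brownian increments.}
Let $\chi$ be the tent function supported in $[0,h]$ with integral one. Let $\beta_1,\beta_2$ be the vorticities of the two shears, with zero for an absent shear, and set
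\[
 \beta(s)=\chi(s)\beta_1+\chi(s-h)\beta_2 .
\]
The flow generated by $\beta$ on $[0,2h]$ is $\Phi$. Moreover $B(\beta,\beta)=0$, $\int|\beta|_1\dd s\le C\eta$ and $\sup_s|\beta|_1\le CN^3$.

By \eqref{hyp}, $\beta$ lies in the Cameron--Martin space of $\zeta$. If $\beta\ne0$, its norm there lies between $c\eta^3h^{-3/2}$ and $Ch^{-3/2}$. Orthogonal projection gives
\[
 \zeta=\zeta^\circ+X\beta,
\]
where $X$ is a centered Gaussian variable independent of $\zeta^\circ$, with standard deviation in $[N^{-5},N^{-4}]$. It is a linear combination of Brownian increments over four intervals of length $h/2$. If $\beta=0$, set $X=0$. Outside an event of probability $Ce^{-c\sqrt N}$,
\begin{equation}
 |X|\le N^{-7/2},\qquad \sup_{s\le\tau}\norm{\zeta^\circ_s}\le1 .
\label{good}
\end{equation}

Fix a path $\zeta^\circ$ satisfying the second bound. For complex $|z|<12$ we solve \eqref{ns} on $[0,\tau]$ with noise $\zeta^\circ+z\beta$, in the form $\omega^z=z\beta+\tw$. The equation for $\tw$ is
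\[
 \partial_s\tw+B(\tw,\tw)+zB(\beta,\tw)+zB(\tw,\beta)=\nu\Delta\tw+z\nu\Delta\beta+\partial_s\zeta^\circ,
 \qquad\tw(0)=\omega_0 .
\]
With a large constant $C_1$, put
\[
 g(s)=C_1\big(R^4+|\beta(s)|_1\big),\qquad \gamma(s)=\frac1R-\int_0^sg .
\]
By \eqref{parameters}, $\int_0^\tau g\le CR^{-2}\le1/(4R)$. For $0\le s\le\tau$ we have
\begin{equation}
 \int_0^s|k|\,g(s')\exp\Big(-|k|\int_{s'}^sg\Big)\dd s'\le1 .
\label{kernel}
\end{equation}
Consider the mild equation in the norm $\sum_k|k|^2[\tw]^\gamma_k$. The terms not involving $\tw$ have norm at most $R^4+C\le2R^4$. The coefficient in \eqref{fourier} is at most $|k|$, and $|k|^2\le4|j|^2|l|^2$. So \eqref{kernel} and $g\ge C_1R^4$ bound the bilinear Duhamel term by $4/(C_1R^4)$. The function $\beta$ involves at most four wave vectors, and $|\beta(s)|_1\le g(s)/C_1$. Hence \eqref{kernel} bounds the terms linear in $\tw$ by $C/C_1$.

For large $C_1$ the mild equation is therefore a contraction on the ball of radius $4R^4$, uniformly in $z$. Its solution is holomorphic in $z$, and
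\begin{equation}
 \sum_k|k|^2e^{|k|/(2R)}\sup_{s\le\tau}\big|\widehat{\tw}_k(s)\big|\le4R^4 .
\label{velocity}
\end{equation}
For real $z$, uniqueness identifies $\omega^z$ with the usual solution.

\paragraph{The adjoint state.}
We construct a solution, holomorphic in $z$, of
\begin{equation}
 \partial_sv=-\kappa\Delta v+L^\top[\omega^z]v\qquad\text{on }[0,\tau].
\label{adjoint}
\end{equation}
Begin on $I=[2h,\tau]$, where $\omega^z=\tw$. Let $\varphi$ be the quadratic polynomial with
\[
 \varphi(2h)=0,\qquad \varphi'(2h)=\kappa(1-4\theta)N^2,\qquad \varphi'(\tau)=\kappa(1-3\theta)N^2 .
\]
Write $\varphi''=b^2$ with $b>0$. Then $N/b\le R^{-25/2}$ by \eqref{parameters}. The concave function $\psi_k(s)=\kappa|k|^2s-\varphi(s)$ has a unique maximum point $s_k$ in $I$. Define
\[
 \widehat{(\mathcal Gw)}_k(s)=\int_{s_k}^se^{\psi_k(s)-\psi_k(s')}\hat w_k(s')\dd s' .
\]
For $s'$ between $s_k$ and $s$, we have $\psi_k(s)-\psi_k(s')\le-b^2(s-s')^2/2$. The kernel therefore has integral at most $2/b$. If $|k|\ge2N$, then $s_k=\tau$ and $\psi_k'\ge\kappa|k|^2/2$, so the integral is at most $2/(\kappa|k|^2)$. In all cases $|k|$ times the integral is at most $4R^{-25/2}$.

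By \eqref{transpose} and \eqref{velocity}, the operator $\mathcal GL^\top[\tw]$ has norm at most $32R^{-17/2}\le R^{-8}$ with respect to $\norm{[w]^\gamma}_{\ell^2}$. This holds for both constant weights $\gamma=0$ and $\gamma=1/(2R)$.

Put $\hat w^0_k(s)=e^{\psi_k(s)-\psi_k(2h)}\hat f_k$. On the support of $\hat f$ the function $\psi_k$ is nonincreasing, so $|\hat w_k^0(s)|\le|\hat f_k|$. The Neumann series for $w=w^0+\mathcal GL^\top[\tw]w$ converges in both norms, uniformly in $z$. Then $v=e^\varphi w$ solves \eqref{adjoint} on $I$, and
\begin{equation}
\begin{gathered}
 \norm{v(2h)-f}\le2R^{-8},\qquad \norm{v(\tau)}\le2e^{\kappa(1-3\theta)N^2\tau},\\
 \sum_ke^{|k|/R}|\hat v_k(2h)|^2\le4e^{N/R}.
\end{gathered}
\label{adjointbounds}
\end{equation}

On $[0,2h]$, solve the mild form of \eqref{adjoint} backward from $v(2h)$. Use the norm $\norm{[v]^\gamma}_{\ell^2}$ with $\gamma(s)=1/(2R)-\int_s^{2h}g$, which is at least $1/(4R)$. By \eqref{transpose}, \eqref{velocity} and the time reversal of \eqref{kernel}, the Duhamel operator has norm at most $C/C_1$. We take $C_1$ large enough that this is at most $1/2$. A second Neumann series gives $\norm{v(0)}\le4e^{N/(2R)}\le e^N$. Thus the initial pairing
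\[
 F(z)=\ip{v(0)}{\rho_0}
\]
is holomorphic for $|z|<12$ and satisfies $|F|\le e^N$.

\paragraph{The pairing at $z=1$.}
Let $V$ solve $\partial_sV=-B(\beta,V)$ on $[0,2h]$ with $V(2h)=f$. Then $V(0)=f\circ\Phi$. Each $V(s)$ is the composition of $f$ with a volume-preserving map that is bounded in $C^2$ together with its inverse. Hence $\norm{\nabla V}\le CN$ and $\norm{\Delta V}\le CN^2$. If $\beta\ne0$, then also $\norm V_{H^{-1}}\le C/N$.

At $z=1$, the difference $v-V$ solves \eqref{adjoint} with the source
\[
 S=-\kappa\Delta V+L^\top[\tw]V+\iota T[\beta]V .
\]
By \eqref{transpose} and \eqref{velocity},
\[
 \int_0^{2h}\norm S\dd s\le C\big(hN^2+hR^4N+\eta/N\big)\le C/N .
\]
The coefficient $\omega^1$ is real, so $B(\omega^1,\cdot)$ is skew-symmetric, and $\int_0^{2h}|\omega^1|_0\dd s\le1$. The backward energy estimate and \eqref{adjointbounds} give $\norm{v(0)-f\circ\Phi}\le CR^{-8}$. With \eqref{signal} this yields
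\begin{equation}
 |F(1)|\ge R^{-7}.
\label{atone}
\end{equation}

\paragraph{The pairing at the actual increments.}
We use Cartan's estimate in the following form \cite[Chapter~I, Theorem~11]{Levin}. Let $G$ be holomorphic on $|z|\le4e$, with $G(0)=1$ and $|G|\le M$, and let $0<\lambda<1$. On $|z|\le2$, outside discs whose radii sum to at most $8\lambda$,
\[
 \log|G(z)|\ge-\Big(2+\log\frac{3e}{2\lambda}\Big)\log M .
\]
Apply this to $G(z)=F(1+z)/F(1)$, with $M=e^{2N}$ and $\lambda=N^{-p-7}$. We obtain
\begin{equation}
 |F(x)|\ge e^{-CN\log N}
\label{cartan}
\end{equation}
for all $x\in[-1,1]$ outside a set of length $16N^{-p-7}$. If $\beta\ne0$, the conditional density of $X$ given $\zeta^\circ$ is at most $N^5$. If $\beta=0$, then $F$ is constant and \eqref{atone} applies directly. So \eqref{good} holds, and \eqref{cartan} holds at $x=X$, with probability at least $1-N^{-p-1}$.

On this event $\omega=\omega^X$, and duality gives $F(X)=\ip{v(\tau)}{\rho_\tau}$. By \eqref{adjointbounds},
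\[
 -\log\norm{\rho_\tau}\le\kappa(1-3\theta)N^2\tau+CN\log N .
\]
Also $A=\int_0^\tau|\omega|_0\dd s\le C|X|+4R^4\tau\le5R^{-58}$. Both parts of \eqref{quotient} now give
\[
 e^{-10A}\kappa\tau Q_\tau^2\le\kappa\int_0^\tau Q_s^2\dd s\le\kappa(1-3\theta)N^2\tau+CN\log N .
\]
Since $\kappa\theta N^2\tau=RN$ and $R/\log N$ is large, it follows that $Q_\tau^2\le(1-2\theta)N^2$. This proves \eqref{descent}.

\paragraph{The partition.}
Fix $t\ge1$ and $N_0\ge N_*$. Define $N_j\uparrow\infty$ by
\[
 N_j-N_{j-1}=N_j^{1-12\delta},\qquad j\ge1 .
\]
Let $R_j,\theta_j,\tau_j$ be the parameters associated with $N_j$, so that $(1-\theta_j)N_j=N_{j-1}$. For $a>12\delta$, comparison with an integral gives
\begin{equation}
 \sum_{j\ge1}N_j^{-a}\le\int_{N_0}^\infty x^{-a-1+12\delta}\dd x=\frac{N_0^{12\delta-a}}{a-12\delta}.
\label{sum}
\end{equation}
In particular $\sum_j\tau_j\le2N_0^{-1/2}\le1/2$ by \eqref{parameters}. The times $t_0=t$ and $t_j=t_{j-1}-\tau_j$ therefore stay in $[1/2,t]$.

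Since $Q$ is bounded on this interval, $Q_{t_j}\le N_j$ for all large $j$. If $Q_t>N_0$, there is thus a $j\ge1$ with $Q_{t_j}\le N_j$ and $Q_{t_{j-1}}>N_{j-1}$. Apply the Markov property at $t_j$, then \eqref{descent}, and \eqref{analytic} with $n=(p+1)/\delta$. The probability of this event for a given $j$ is at most $CN_j^{-p-1}(1+\norm{\omega_0}^r)$, where $r=2n$. By \eqref{sum},
\[
 \Prob(Q_t>N_0)\le CN_0^{-p-1/2}\big(1+\norm{\omega_0}^r\big)\qquad\text{for every }N_0\ge N_* .
\]
Integrating this tail bound proves \eqref{moments}.

It remains to prove \eqref{rate}. Put $Y_n=\int_{n+1}^{n+2}(\kappa Q_s^2+2|\omega_s|_0)\dd s$. Use \eqref{moments} with $\varepsilon/2$ in place of $\varepsilon$, together with \eqref{analytic} and the Markov property. For some $r\ge2$ and $U_n=\norm{\omega_n}^r$, they give
\[
 \E[Y_n\mid\F_n]\le C\big(\kappa^{-3-\varepsilon}+U_n\big),\qquad \sup_n\E Y_n^2<\infty .
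\]
The strong law for martingale differences, applied separately to even and odd $i$, shows that $\sum_{i<n}(Y_i-\E[Y_i\mid\F_i])=o(n)$ almost surely. By \eqref{enstrophy}, $\E[U_{n+1}\mid\F_n]\le e^{-\nu}U_n+C$ and $\sup_n\E U_n^2<\infty$. The same strong law gives
\[
 (1-e^{-\nu})\sum_{i<n}U_i\le Cn+o(n)\qquad\text{almost surely}.
\]
Hence $\limsup_nn^{-1}\sum_{i<n}Y_i\le C\kappa^{-3-\varepsilon}$. Finally, \eqref{quotient} gives $\log\norm{\rho_t}\ge\log\norm{\rho_1}-\sum_{i<n}Y_i$ for $1\le t\le n+1$, which proves \eqref{rate}. \qed

\section{A consequence for pairs of solutions}

Backward uniqueness prevents two solutions of \eqref{ns} with the same noise from meeting, but it allows their distance to decay superexponentially. Corollary~\ref{cor:pairs} excludes this. It also shows that, with high probability, finitely many Fourier modes control the distance between the two solutions. Let $\Pi_N$ denote the projection onto the modes $|k|\le N$.

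\begin{corollary}\label{cor:pairs}
Assume \eqref{hyp}, and let $p\ge1$. There are constants $C,r$, depending only on $\nu$, the noise and $p$, with the following property. Let $\omega',\omega''$ solve \eqref{ns} with the same noise and distinct deterministic data in $H$, and put $\rho=\omega'-\omega''$. Then almost surely
\[
 \liminf_{t\to\infty}\frac1t\log\norm{\rho_t}\ge-C,
\]
and for all $t\ge1$ and $N\ge1$,
\[
 \Prob\big(\norm{\rho_t}>2\norm{\Pi_N\rho_t}\big)\le CN^{-p}\big(1+\norm{\omega'_0}^r+\norm{\omega''_0}^r\big).
\]
\end{corollary}

\begin{proof}
The difference solves \eqref{linear} with $\iota=1$, $\kappa=\nu$ and coefficient $\omega=(\omega'+\omega'')/2$. The proof of Theorem~\ref{thm:main} uses \eqref{ns} only through \eqref{enstrophy}, \eqref{analytic}, the Markov property, and the holomorphic family satisfying \eqref{velocity}. The first two estimates hold for each solution, and the pair is Markov.

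In \eqref{descent}, assume the analytic bound for both initial states. Under the noise $\zeta^\circ+z\beta$, each solution has the form $z\beta+\tw$ with $\tw$ holomorphic in $z$ and satisfying \eqref{velocity}. The same is then true of their average. The rest of the proof is unchanged and gives \eqref{moments} and \eqref{rate}, with $\norm{\omega'_0}^r+\norm{\omega''_0}^r$ in place of $\norm{\omega_0}^r$.

If $Q_t\le N/2$, the modes $|k|>N$ carry at most a quarter of $\norm{\rho_t}^2$. The last assertion therefore follows from \eqref{moments} and Markov's inequality.
\end{proof}

\paragraph{AI disclosure.} This paper was written by an AI system. Its proofs have not been formally verified.

\begin{thebibliography}{99}
\small
\bibitem{AN} S.~Agmon and L.~Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.
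\bibitem{AS} A.~Agrachev and A.~Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005), 108--152.
\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes, \emph{Probab. Theory Related Fields} 179 (2021), 777--834.
\bibitem{Chemin} J.-Y.~Chemin, Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray, \emph{S\'emin. Congr.} 9 (2004), 99--123.
\bibitem{CC} R.~Chemnitz and D.~Chemnitz, Mixing at the Batchelor scale for white-in-time flows, arXiv:2512.04297.
\bibitem{CR} W.~Cooperman and K.~Rowan, Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing, preprint, 2024.
\bibitem{FT} C.~Foias and R.~Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989), 359--369.
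\bibitem{HM} M.~Hairer and J.~C.~Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006), 993--1032.
\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, arXiv:2411.10419.
\bibitem{HR} M.~Hairer and T.~Rosati, Spectral gap for projective processes of linear SPDEs, preprint, 2023.
\bibitem{HL} F.~Huang and Z.~Liu, A counterexample to single-control null controllability of stochastic heat equations, arXiv:2611.34337.
\bibitem{KS} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.
\bibitem{Levin} B.~Ya.~Levin, \emph{Distribution of Zeros of Entire Functions}, revised edition, American Mathematical Society, 1980.
\bibitem{MD} C.~J.~Miles and C.~R.~Doering, Diffusion-limited mixing by incompressible flows, \emph{Nonlinearity} 31 (2018), 2346--2359.
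\bibitem{Pie} R.~T.~Pierrehumbert, Tracer microstructure in the large-eddy dominated regime, \emph{Chaos Solitons Fractals} 4 (1994), 1091--1110.
\bibitem{PR} S.~Punshon-Smith and T.~Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations, arXiv:2609.01697.
\bibitem{Rowan} K.~Rowan, Superexponential dissipation enhancement on $\T^d$, preprint, 2025.
\bibitem{Stacy} D.~Stacy, Lyapunov exponents for passive scalars in white-in-time flows, arXiv:2609.26588.
\end{thebibliography}

\end{document}
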